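\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\Z{\mathbb Z}
\newcommand\Bi{\operatorname{Bi}}
\newcommand\ord{\operatorname{ord}}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cA{\mathcal A}

\title[Comb sort on a random permutation]
{The number of passes needed by comb sort and its relatives on a random
permutation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Comb sort, shaker sort and brick sort are variants of Shellsort that do a linear amount of work for each increment. They sort every array of length $n$ with Pratt's $O(\log^2n)$ increments, and in the worst case $(\log n)^{2-o(1)}$ increments are necessary. We show that $(\log n)^{3/2+o(1)}$ explicit increments suffice for almost all permutations. Moreover, $O(\log n\log\log n)$ increments suffice to put all but $o(n)$ of the keys in their final positions.

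The proofs describe the partly sorted array by conditionally independent binomial variables, and show that the rounding errors made when the increment changes cancel.
\end{abstract}

\maketitle

\section{Introduction}

Shellsort \cite{Shell} goes through a sequence of increments $h$, and for each of them sorts the subarrays formed by every $h$th key. Several variants replace this sorting by a fixed sequence of $O(n)$ compare-exchanges. (For $i<j$, the compare-exchange $(i,j)$ puts the smaller of the two keys in position $i$ and the larger in position $j$.) We treat these variants together.

\begin{definition}
An \emph{$h$-pass} is a sequence of compare-exchanges of the form $(i,i+h)$, $1\le i\le n-h$, in which each of them occurs at least once.
\end{definition}

\emph{Comb sort}, due to Dobosiewicz \cite{Dob}, takes the indices $i$ in increasing order. \emph{Shaker sort}, due to Incerpi and Sedgewick \cite{IS87}, takes them in increasing and then in decreasing order. \emph{Brick sort}, see \cite{Sed}, takes first all $i$ with $\lfloor i/h\rfloor$ even and then the others, so its passes have depth 2. The basic positive result is due to Pratt; the terminology is explained in Section~\ref{Snot}.

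\begin{prop}[\cite{Pratt}]\label{PP}
If an array is $2h$-sorted and $3h$-sorted, then any $h$-pass makes it $h$-sorted.
\end{prop}

(In each subarray, the inversions are disjoint pairs of neighbours.) It follows that the $O(\log^2n)$ increments $2^i3^j<n$, in decreasing order, sort every input. In the worst case this is almost optimal: whatever the increments, $\Omega(n(\log n/\log\log n)^2)$ comparisons are needed, see Poonen \cite{Poonen} and Plaxton and Suel \cite{PS}, and also Cypher \cite{Cypher}.

On random input, experiments \cite{Dob,IS87,Sed} indicate that far fewer passes are enough, and the variants have therefore been proposed as networks that sort almost all permutations. Their average-case complexity is an old open problem, see the surveys \cite{Sed,Vit} and the discussion in \cite{Goodrich}. Brejov\'a \cite{Brejova} proved lower bounds for the case of $O(\log n)$ passes. We know of no earlier upper bound on the average that improves on Pratt's, and thus of no proof that random inputs are easier than the worst ones.

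We prove here that they are easier, by a power of $\log n$. The results are given in Section~\ref{Smain}; they do not reach the order $\log n$ suggested by the experiments. Sections~\ref{Ssort}--\ref{Sstar} contain common tools. The first theorem is proved in Sections~\ref{Sinc}--\ref{Spf1} and the second, independently, in Sections~\ref{Sshape}--\ref{Spf2}.

\begin{remark}
For Shellsort itself, Du and Wan \cite{DW} recently obtained average time $O(n\log n)$. There, insertion sort spends extra time wherever it is needed, which a pass cannot do. Data-oblivious algorithms with $O(n\log n)$ comparisons are also known \cite{AKS,LP,Goodrich}, but they are not composed of $h$-passes.
\end{remark}

\begin{remark}
Increments with large common factors were used for the worst case by Incerpi and Sedgewick \cite{IS85}, and our input model is that of the three-pass analysis by Janson and Knuth \cite{JK}. We view the process as repeated averaging and rounding, as in load balancing \cite{FS}. That smooth noise makes rounding errors uniform is a principle from quantization theory \cite{Widrow}.
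\end{remark}

\section{Definitions and notation}\label{Snot}

\subsection{Arrays}
A \emph{class} mod $h$ is a residue class of positions. The operator $S_h$ sorts each class mod $h$, and an array $a$ is \emph{$h$-sorted} if $S_ha=a$. The \emph{width} of $a$ is the largest $j-i$ with $i<j$ and $a(i)>a(j)$, or 0 if $a$ is sorted.

\subsection{Configurations}
A \emph{configuration} is a map $x:\Z\to\{0,1\}$ that is 0 near $-\infty$ and 1 near $+\infty$. A 0--1 array on $[n]:=\{1,\dots,n\}$ is made into a configuration by padding with 0 to the left and 1 to the right. The operators $S_h$ act on configurations, preserve the pointwise order, and commute with the shifts $\tau_zx(i):=x(i-z)$.

Let $\theta_h(c)$ be the position of the first 1 of $S_hx$ in the class $c$ mod $h$, and let $w_h(c)=w_h(c;x):=\theta_h(c)-h/2$. We omit $c$ when $h=1$. If $d\mid h$, then $S_h$ does not change $w_d$, and
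\begin{equation}\label{avg}
w_d(c)=\frac dh\sum_{c'\bmod h:\ c'\equiv c\ (d)}w_h(c').
\end{equation}
Indeed, this is clear if $x$ is $d$-sorted, and exchanges within a class mod $d$ affect neither side. Let $x^{(a)}(i):=x(a+hi)$; we say that $x$ is the \emph{interleaving} of $x^{(0)},\dots,x^{(h-1)}$. If $\gcd(q,h)=1$ and $a+hc_a\equiv c\pmod q$, then \eqref{avg} gives
\begin{equation}\label{add}
w_q(c;x)-w_1(x)=\sum_{a=0}^{h-1}\bigl(w_q(c_a;x^{(a)})-w_1(x^{(a)})\bigr).
\end{equation}
For a 0--1 array, $N(x;q,c)$ is the number of ones in $[n]$ in the class $c$ mod $q$, and $|x|$ is the total number of ones in $[n]$.

\subsection{Asymptotic notation}
We let $L:=\log n$ and assume that $n$ is large. All implicit constants are absolute. A quantity is \emph{negligible} if it is at most $\exp(-\Omega(L^3))$, and an event holds \emph{w.v.h.p.} if its complement has negligible probability. Union bounds over $n^{O(1)}$ events are used without comment. Two distributions are \emph{close} if their total variation distance is negligible.

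$\Bi(m)$ is a sum of $m$ independent fair bits, $e(\alpha):=e^{2\pi\mathrm i\alpha}$, and $\|\alpha\|$ is the distance from $\alpha$ to $\Z$.

\section{Main results}\label{Smain}

In both theorems, the input is a uniformly random permutation of $[n]$, and one pass, of any kind, is made for each increment.

\begin{theorem}\label{T1}
There is an explicit sequence of
\[
O\bigl((\log n)^{3/2}(\log\log n)^{5/2}\bigr)
\]
increments for which the output is sorted with probability $1-\exp(-\Omega(\log^3n))$.
\end{theorem}

As usual, the algorithms may end with an insertion sort, which costs $O(n)$ on a sorted array and $O(n^2)$ always.

\begin{corollary}
With suitable increments, comb sort, shaker sort and brick sort have average running time $O\bigl(n(\log n)^{3/2}(\log\log n)^{5/2}\bigr)$. In particular, the worst-case lower bound $\Omega(n(\log n/\log\log n)^2)$ does not extend to the average case.
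\end{corollary}

If we disregard the most extreme keys, we come within a factor $\log\log n$ of the information-theoretic bound.

\begin{theorem}\label{T2}
Let $k_0:=\lceil n/\log^2n\rceil$. There is an explicit sequence of $O(\log n\log\log n)$ increments of the form $2^i3^j$ such that, with probability $1-\exp(-\Omega(\log^3n))$, the $k_0$ smallest keys end in the first $k_0$ positions, the $k_0$ largest end in the last $k_0$ positions, and every other key ends in its correct position.
\end{theorem}

Pratt's passes, restricted to the two end segments, use $O(n)$ comparisons.

\begin{corollary}
Comb sort with the increments in Theorem~\ref{T2}, followed by comb sort with Pratt's increments on the two end segments, is a network with $O(n\log n\log\log n)$ comparators that sorts all but a fraction $\exp(-\Omega(\log^3n))$ of the permutations.
\end{corollary}

\begin{remark}
Our sequences depend on $n$ and are not monotone, as is allowed in the lower bounds of \cite{Poonen,PS}. The constants are large, and we do not suggest the sequences for practical use.
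\end{remark}

\begin{problem}
Do $O(\log n\log\log n)$ passes suffice also for the extreme keys? Do $O(\log n)$ passes suffice for shaker sort?
\end{problem}

\section{Preliminaries on sorting}\label{Ssort}

\begin{lemma}\label{Lsim}
Suppose that the array $a$ has width less than $Qd$, where $Q\ge2$.
\begin{enumerate}
\item The $O(\log^2Q)$ passes with increments $2^i3^jd<Qd$, in decreasing order, produce $S_da$.
\item If $\{p,v\}=\{2,3\}$ and $a$ is $pd$-sorted, then the $O(\log Q)$ increments $v^id<Qd$ suffice.
\end{enumerate}
\end{lemma}

\begin{proof}
The array is $g$-sorted for all $g\ge Qd$, and $S_h$ maps $g$-sorted arrays to $g$-sorted arrays \cite[Theorem 5.2.1K]{Knuth}. By induction, Proposition~\ref{PP} applies to every pass. The result is $d$-sorted, and no key has left its class mod $d$.
\end{proof}

It is thus enough to bound the widths along a suitable sequence of operators $S_d$. The $k$th \emph{threshold array} of a permutation is obtained by replacing the $k$ largest keys by 1 and the others by 0. This commutes with compare-exchanges, and the width of a permutation is the largest width of its threshold arrays.

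Reversing the positions and interchanging 0 and 1 preserves widths and commutes with $S_d$, so we may assume $1\le k\le n/2$. The $k$th threshold array of a random permutation consists of independent bits with mean $u:=k/n$, conditioned on their sum being $k$; this event has probability at least $1/(n+1)$. \emph{We therefore assume from now on that the input consists of independent bits with mean $u\in[1/n,1/2]$.} Any bound on widths that holds w.v.h.p.\ in this model holds w.v.h.p.\ for the threshold array.

\begin{lemma}\label{Lmono}
If $x$ is obtained from this input by a fixed sequence of operators $S_d$, then $\P(x(i)=1)$ is nondecreasing in $i\in\Z$.
\end{lemma}

\begin{proof}
The padded input stochastically dominates its shift by $\tau_1$, and the operators are monotone and commute with $\tau_1$.
\end{proof}

\section{Preliminaries on sums of random variables}

A family of functions of independent random variables is \emph{read-$R$} if each variable is an argument of at most $R$ of the functions. Finner's inequality gives $\E e^{\lambda\sum Y_i}\le\prod_i(\E e^{R\lambda Y_i})^{1/R}$ for such a family. Hence the bounds of Hoeffding and Chernoff hold with their exponents divided by $R$.

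\begin{prop}[\cite{Finner,GLSS}]\label{Pread}
Let $Y_1,\dots,Y_m$ be read-$R$, with sum $S$. If all $|Y_i|\le1$, then $\P(|S-\E S|\ge a)\le2e^{-a^2/(2Rm)}$ for $a>0$. If all $Y_i\in[0,1]$, then $\P(S\le\frac12\E S)\le e^{-\E S/(8R)}$.
\end{prop}

Say that an integer-valued random variable is \emph{$m$-smooth} if its distribution is close to a mixture of translates of $\Bi(m)$. Let
\[
\omega(M):=\sum_j\min\{\P(M=j),\P(M=j+1)\}.
\]
Part (3) below is the Bernoulli part decomposition \cite{Mineka,McDonald}.

\begin{lemma}\label{Lsmooth}
Let $m\ge L^6$ and $L^2\le v\le n$, and let $N$ be $m$-smooth.
\begin{enumerate}
\item If $m\ge L^4v^2$, then $N\bmod v$ is close to uniform.
\item For any integer $a$, up to a negligible additive error,
\[
\omega\bigl(\lfloor(N-a)/v\rfloor\bigr)\ge
\Omega\bigl(L^{-2}\min(\sqrt m,v)\bigr)\,\P(N\equiv a\bmod v).
\]
\item If the $M_i$ are independent and $\sum_i\omega(M_i)\ge2m$, then $\sum_iM_i$ is $m$-smooth, with error at most $e^{-m/4}$.
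\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use Fourier inversion and
\begin{equation}\label{cos}
|\E e(\alpha\Bi(m))|=|\cos\pi\alpha|^m\le e^{-4m\|\alpha\|^2}.
\end{equation}

(2) Since $\omega$ is a concave function of the distribution, and Lipschitz in total variation, we may take $N=\Bi(m)$. Let $g:=\lfloor L^{-2}\min(\sqrt m,v)\rfloor$. Consider $j\equiv a\pmod v$ with $|j-m/2|\le L^2\sqrt m$; the remaining $j$ have negligible total probability. Within distance $g$ of $j$, consecutive binomial probabilities have ratio $1+O(L^2/\sqrt m)$. Thus both $[j-g,j)$ and $[j,j+g)$ have probability $\Omega(g)\P(N=j)$. They give consecutive values of $\lfloor(N-a)/v\rfloor$, and we sum over $j$.

(3) For every $j$, set aside the mass $\frac12\min\{\P(M_i=j),\P(M_i=j+1)\}$ at each of $j$ and $j+1$. This represents $M_i$ as $M_i'+\eta_i\beta_i$, where $\eta_i$ is an indicator with mean $\omega(M_i)$ and $\beta_i$ is a fair bit independent of $(M_i',\eta_i)$. Finally, $\P(\sum\eta_i<m)\le e^{-m/4}$.
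\end{proof}

\section{Arrays with hidden bits}\label{Sstar}

Generate the input by putting, independently in each position of $[n]$, a \emph{star} with probability $2u$ and 0 otherwise; each star hides an independent fair bit. A \emph{starred $h$-sort} does the following in each class mod $h$: all stars except the rightmost are replaced by their hidden bits, and the class is then arranged in the order $0\cdots0\,{*}\,1\cdots1$. On the underlying 0--1 array, this is just $S_h$. Given the visible history of any sequence of starred sorts, the bits that are still hidden are independent and fair.

\begin{lemma}\label{Lconv}
Consider a class with $\nu$ stars, of which $b$ hide a $1$. After a starred sort, let $\sigma$ be the position of its star, if any, and $\theta$ the position of the first $1$ in the underlying configuration. Then, conditioned on the visible history before the sort, and with $0/0:=0$,
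\[
\P(\sigma=i)=\E\Bigl[\frac{2b}{\nu}\mathbf1\{\theta=i\}\Bigr]\le2\P(\theta=i).
\]
\end{lemma}

\begin{proof}
The bit $\beta$ that remains hidden is independent of $\sigma$, and $\beta=1$ implies $\sigma=\theta$. Moreover, $b$ determines $\theta$, and $\P(\beta=1\mid b)=b/\nu$.
\end{proof}

\section{Increments with a sliding window of prime factors}\label{Sinc}

In Sections~\ref{Sinc}--\ref{Spf1}, let
\[
K:=\exp\sqrt{L\log L},\qquad P:=K^{100},\qquad J:=\lceil\log_2L\rceil+2.
\]
Let $\ell_1>\dots>\ell_r$ be the $r$ largest primes below $P$, with $r$ maximal such that their product is at most $n$. By the prime number theorem they exceed $P/2$, so $r\sim\frac1{100}\sqrt{L/\log L}$ and $L^{10r}\le K$.

For $t=0,\dots,r-2$, let $p_t:=\ell_{2t+1}\ell_{2t+2}$, and let $v_t=\ell_{r+t+1}$ be the largest prime less than both $\ell_{r+t}$ and $L^{-4}\sqrt{p_t}$. The $\ell_i$ decrease, and each $v_t$ is among the $r$ largest primes below $L^{-4}\sqrt{p_s}$ for some $s\le t$. Induction and the prime number theorem give
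\begin{equation}\label{vt}
\tfrac12L^{-4}\sqrt{p_t}\le v_t\le L^{-4}\sqrt{p_t},\qquad P/K\le\ell_i\le P.
\end{equation}
Define $d_t:=\ell_{2t+1}\cdots\ell_{r+t}$ and $\rho_t:=d_t/d_{t+1}=p_t/v_t$. Then $n/P\le d_0\le n$ and
\begin{equation}\label{rho}
K^{99}\le\rho_t\le K^{101},\qquad\rho_t\ge L^8v_t.
\end{equation}
We stop at $T:=r-J-6$, so that
\begin{equation}\label{frozen}
p_t\mid d_s\quad\text{if }\max(0,t-J-4)\le s\le t\le T.
\end{equation}

\emph{Step $t$}, for $0\le t\le T$, is a starred $d_t$-sort. Let $x_t$ be the underlying array and $\cF_t$ the visible history after step $t$; the index $-1$ refers to the input. Let $N_t(c):=N(x_t;d_t,c)$, and let $\nu_t(c)$ be the number of stars in the class $c$ mod $d_t$ just before step $t$. Given $\cF_{t-1}$, the $N_t(c)$ are independent translates of $\Bi(\nu_t(c))$.

A class $c$ mod $d_{t+1}$ meets $p_t$ classes mod $d_t$, its \emph{parents}, and these are distinct mod $p_t$. Each class mod $d_t$ is a parent of $v_t\le P$ classes. A parent $c'$ contributes
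\begin{equation}\label{floor}
\lfloor(N_t(c')-a)/v_t\rfloor+1
\end{equation}
to $N_{t+1}(c)$, for a nonrandom $a\in[v_t]$, and its first 1 lies in the class $c$ if and only if $N_t(c')\equiv a\pmod{v_t}$.

We want to show that the rounding errors in \eqref{floor} cancel. While the ones are sparse, this follows from bounded dependence. Later, it follows because there are enough stars to make the residues uniform.

\section{The number of stars in a class}

Let $\delta_t:=un/d_t$, and let $t_0$ be the first $t\ge0$ with $\delta_t>K^{-3}$, or $T+1$ if there is no such $t\le T$.

\subsection{The sparse steps}\label{SSsparse}
Let $\Lambda:=\lceil L^3\rceil$. In the \emph{modified process}, a class that has more than $\Lambda$ nonzero symbols in $[n]$ at a step $t<t_0$ has them all replaced by 0. At such a step, a nonzero symbol can thus move only to one of the last $\Lambda$ positions of its class. Each input position therefore influences at most $\Lambda^r\le K$ positions at any time before step $t_0$.

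For $t\le t_0$, the \emph{cone} of a class mod $d_t$ is the nonrandom set of input positions from which the class can be reached by such moves in steps $0,\dots,t-1$. The input in the cone determines the contents of the class, and distinct nonzero symbols in the class come from distinct stars in the cone. The cone has size at most $(2n/d_0)\prod_{s<t}2\Lambda\rho_s\le Kn/d_t$. Hence its number of stars is binomial with mean at most $2K\delta_t$. For $t<t_0$, this number exceeds $\Lambda$ with probability at most $(2K^{-2})^\Lambda$.

Consequently, the modified and true processes agree w.v.h.p., and we may use either. The modified process has the following properties, as a function of the input.
\begin{itemize}
\item[(R1)] If $t\le t_0+J+1$, the counts $N_t(c)$ form a read-$P^{J+2}$ family.
\item[(R2)] If $t_0\le t\le t_0+J+1$, each $\nu_{t+1}(c)$ is the sum of a read-$K$ family of indicators.
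\end{itemize}
For (R1), each step after $t_0$ multiplies the number of influenced classes by at most $P$. For (R2), there is one indicator for each parent $c'$. By \eqref{frozen}, it depends only on the contents of the class $c'$ mod $p_t$ before step $t_0$, and these classes are disjoint.

\begin{lemma}\label{Lentry}
If $t_0<T$, then for some $t_1\in\{t_0,t_0+1\}$, w.v.h.p.\ $\nu_{t_1}(c)\ge K$ for all $c$.
\end{lemma}

\begin{proof}
Write $\delta:=\delta_{t_0}$ and, if $t_0\ge1$, $\rho':=\rho_{t_0-1}$.

\emph{Case 1: $\delta\ge K^3$.} We take $t_1=t_0$. If $t_0=0$, then $\nu_0(c)$ is binomial with mean at least $\delta$. Otherwise, consider a position $i\in(n-d_{t_0-1},n]$. A star that is alone in its class moves to the last position of the class. The number of input positions from which a star moving in this way arrives at $i$ after step $t_0-1$ is at least
\[
\lfloor n/d_0\rfloor\prod_{s<t_0-1}\lfloor\rho_s\rfloor\ge n/(4d_{t_0-1}).
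\]
With probability at least $\frac12\delta_{t_0-1}(1-2K^{-2})\ge\delta_{t_0-1}/4$, one of them holds the only star in the cone of the class $i$ mod $d_{t_0-1}$, and then $i$ gets a star. The class $c$ contains at least $\rho'/2$ such $i$, and their star indicators are read-$K$. Their sum has mean at least $\delta/8$, so Proposition~\ref{Pread} applies.

\emph{Case 2: $K^{-3}<\delta<K^3$.} We take $t_1=t_0+1$. Write $d:=d_{t_0}$, $d':=d_{t_0+1}$, $\rho:=d/d'$ and $f(i):=\P(x_{t_0}(i)=1)$. By the bound on cones, w.v.h.p.\ every class mod $d$ has at most $K^5$ nonzero symbols in $[n]$. The expected number of classes with a 1 in $[n]$ is therefore
\[
\sum_{n-d<i\le n}f(i)\ge un/(2K^5).
\]
Let $W$ be the number of classes mod $d$ whose first 1 lies in $[n]$ and in the class $c$ mod $d'$. By Lemma~\ref{Lmono},
\[
\E W=\sum_{i\le n,\ i\equiv c}\bigl(f(i)-f(i-d)\bigr)
\ge\sum_{i\le n,\ i\equiv c}\bigl(f(i)-f(i-\lfloor\rho\rfloor d')\bigr).
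\]
The right side is the sum of $f$ over the last $\lfloor\rho\rfloor$ positions $i\le n$ of the class $c$. Since $f(i)$ is at least the average of $f$ over $(i-d',i]$, we obtain $\E W\ge un/(2K^5d')-2\ge K^{90}$.

Suppose that a class counted by $W$ has $b=0$ in Lemma~\ref{Lconv}. Then it held a visible 1 in $[n]$ before step $t_0$, so $t_0\ge1$. W.v.h.p., only classes from a fixed set of at most $2K^5\rho$ can be counted by $W$. Each has at most $2\Lambda\rho'$ positions that could hold this 1. A visible 1 in a given position requires two stars in the corresponding cone at step $t_0-1$, which has probability at most $(2K\delta/\rho')^2$. By \eqref{rho}, the expected number of such classes is at most $K^{16}$.

For the other classes counted by $W$, w.v.h.p.\ $b/\nu\ge K^{-5}$. Hence Lemma~\ref{Lconv} gives $\E\nu_{t_0+1}(c)\ge K^{85}$, and we conclude by (R2) and Proposition~\ref{Pread}.
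\end{proof}

\subsection{The later steps}
Let $\cA_t\in\cF_{t-1}$ be the event that $\nu_t(c)\ge\rho_{t-1}/10$ for all $c$. For $t_0+J+2\le s\le T$, let $G_s$ be the event that
\[
\P(\cA_t^{\mathsf c}\mid\cF_{s-J-1})\le1/n\quad\text{for all }s-J\le t\le s.
\]

\begin{lemma}\label{Lunif}
On $G_s$, the distribution of each $N_s(c)\bmod v_s$ given $\cF_{s-J-1}$ is close to uniform.
\end{lemma}

\begin{proof}
Condition throughout on $\cF_{s-J-1}$, and assume $G_s$. Define
\[
m_{s-J}:=\lceil K\rceil,\qquad
m_{t+1}:=\bigl\lceil L^{-3}\rho_t\min(\sqrt{m_t},v_t)\bigr\rceil\ge K.
\]
We claim that every $N_t(c)$ is $m_t$-smooth for $s-J\le t\le s$. This holds for $t=s-J$, since $G_s$ implies $\cA_{s-J}$.

Suppose that it holds for some $t<s$. By \eqref{frozen}, the classes mod $p_t$ evolve independently during steps $s-J,\dots,t$. Hence the contributions \eqref{floor} to $N_{t+1}(c)$ are independent. By Lemma~\ref{Lconv}, the expected number of parents with their first 1 in the class $c$ is at least $\frac12\E\nu_{t+1}(c)\ge\rho_t/30$. Lemma~\ref{Lsmooth}(2) shows that the sum of $\omega$ over the contributions is $\Omega(L^{-2}\rho_t\min(\sqrt{m_t},v_t))\ge2m_{t+1}$. The claim follows by Lemma~\ref{Lsmooth}(3).

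Let $y_t:=m_t/v_t^2$. By \eqref{rho} and $v_{t+1}<v_t$, we have $y_{t+1}\ge L^5\min(\sqrt{y_t},1)$. Since $y_{s-J}\ge P^{-2}$ and $2^{J-1}\ge2L$, it follows that $y_{s-1}\ge P^{-1/L}\ge1/e$. Thus $y_s\ge L^4$, and Lemma~\ref{Lsmooth}(1) applies.
\end{proof}

\begin{lemma}\label{Lgood}
W.v.h.p., $G_s$ holds for all $t_0+J+2\le s\le T$.
\end{lemma}

\begin{proof}
Let first $t_0\le t\le t_0+J+1$, and suppose that w.v.h.p.\ all $\nu_t(c)\ge K$. Then w.v.h.p.\ $b\ge\nu/4$ in every class at step $t$. With $f(i):=\P(x_t(i)=1)$, Lemmas~\ref{Lconv} and~\ref{Lmono} give
\[
\E\nu_{t+1}(c)\ge\frac12\sum_{i\equiv c\ (d_{t+1})}\bigl(f(i)-f(i-d_t)\bigr)-1
\ge\frac12\lfloor\rho_t\rfloor-1.
\]
By (R2), $\cA_{t+1}$ holds w.v.h.p. Starting from Lemma~\ref{Lentry}, we obtain $\cA_t$ for $t_0+2\le t\le t_0+J+2$. (The error probabilities do not accumulate, since the preceding step enters only through the bound on the mean.)

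Next, let $s\ge t_0+J+2$ and condition on $\cF_{s-J-1}$. By \eqref{frozen}, $\nu_{s+1}(c)$ is a sum of $p_s$ independent indicators. On $G_s$, each has mean at least $\frac12(1/v_s-2/n)\ge1/(3v_s)$, by Lemmas~\ref{Lconv} and~\ref{Lunif}. The inequalities of Chernoff and Markov yield
\[
\P(\cA_{s+1}^{\mathsf c})\le ne^{-K}+\P(G_s^{\mathsf c}),\qquad
\P(G_s^{\mathsf c})\le n\sum_{t=s-J}^s\P(\cA_t^{\mathsf c}).
\]
Iterating multiplies the initial negligible errors by at most $n^{2r}=e^{o(L^2)}$, so they remain negligible.
\end{proof}

\section{Sorting all keys}\label{Spf1}

For $s<T$ and $q\mid d_s$, define
\[
E_s(q,c):=N(x_s;qv_s,c)-N(x_s;q,c)/v_s.
\]

\begin{lemma}\label{Lerr}
W.v.h.p., $|E_s(q,c)-\E E_s(q,c)|\le P^{J/2+2}\sqrt{d_s/q}$.
\end{lemma}

\begin{proof}
As in \eqref{floor}, $E_s(q,c)$ is a sum of $d_s/q$ rounding errors
\[
\lfloor(N_s(c')-a)/v_s\rfloor+1-N_s(c')/v_s\in[-1,1],
\]
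one for each class $c'$ mod $d_s$ with $c'\equiv c\pmod q$. If $s\le t_0+J+1$, use (R1) and Proposition~\ref{Pread}.

Otherwise, condition on $\cF_{s-J-1}$. The errors are then a read-$P^J$ family of functions of the independent counts $N_{s-J}(\cdot)$. Each depends only on $N_s(c')\bmod v_s$. By Lemmas~\ref{Lunif} and~\ref{Lgood}, its conditional mean therefore differs w.v.h.p.\ negligibly from a constant, and thus from its unconditional mean. Proposition~\ref{Pread} applies again.
\end{proof}

\begin{lemma}\label{Lwidth}
W.v.h.p., $x_t$ has width at most $2P^Jd_t$ for all $t\le T$.
\end{lemma}

\begin{proof}
Fix $t$ and $c$. For $s\le t$, let $q_s:=\gcd(d_s,d_t)=\prod_{2t<i\le r+s}\ell_i$ and $D_s:=N(x_s;q_s,c)-|x_s|/q_s$. If $r+s\le2t$, then $q_s=1$ and $D_s=0$. If $r+s\ge2t$ and $s<t$, then $q_{s+1}=q_sv_s$ divides $d_{s+1}$, so
\begin{equation}\label{tel}
q_{s+1}D_{s+1}=q_sD_s+q_sv_sE_s(q_s,c).
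\end{equation}
For $r+s\ge2t$, we have by \eqref{vt}
\begin{equation}\label{loss}
\frac{q_s}{d_t}\sqrt{\frac{d_s}{q_s}}=\prod_{j=s}^{t-1}\frac{\sqrt{p_j}}{v_j}\le(2L^4)^r\le K.
\end{equation}
Since $q_0\mid d_0$, the variable $D_0$ is linear in the input, and Hoeffding's inequality gives $|D_0-\E D_0|\le P\sqrt{d_0/q_0}$ w.v.h.p. We sum \eqref{tel}, divide by $q_t=d_t$, and use \eqref{loss} and Lemma~\ref{Lerr}. This gives $|D_t-\E D_t|\le P^{J/2+5}$ w.v.h.p.

By Lemma~\ref{Lmono}, the expected counts in any two classes mod $d_t$ differ by at most 1, so $|\E D_t|\le1$. Thus w.v.h.p.\ any two of the counts $N_t(c)$ differ by at most $2P^J$. If $i<j$, $x_t(i)=1$ and $x_t(j)=0$, then $N_t(i)\ge(n-i)/d_t$ and $N_t(j)\le(n-j)/d_t$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $Q:=P^{2J+7}$, and use the passes of Lemma~\ref{Lsim}(1) for $d=d_0,\dots,d_T$ and finally $d=1$. We have $n\le Pd_0$, $\rho_t\le P^2$ and $d_T\le P^{J+6}$. By Lemma~\ref{Lwidth}, applied to all threshold arrays, the hypothesis of Lemma~\ref{Lsim} holds w.v.h.p.\ every time. The output is then sorted. The number of passes is $O(r\log^2Q)=O(L^{3/2}(\log L)^{5/2})$.
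\end{proof}

\section{A sequence of random shapes}\label{Sshape}

The construction above loses a factor $L^4$ at each step, see \eqref{loss}, and this forces the steps to be large. For Theorem~\ref{T2} we use steps of bounded size, without such a loss.

Let $\{p,v\}=\{2,3\}$, and let $a=O(L)$ be a large integer with $p^a\le n$. Define $V_0:=1$ and $\lambda_t:=p^t/V_t^2$. We call $t$ a \emph{splitting time} if $\lambda_t\ge1$ and $t<a-t_*$, where $t_*$ is a constant chosen below. Let $V_{t+1}:=vV_t$ at splitting times, and $V_{t+1}:=V_t$ otherwise. By induction, $1\le\lambda_t<p$ at splitting times, $\lambda_t=\Theta(1)$ and $V_{t+1}^2\le9p^t$ always, and $\lambda_a\ge p^{t_*}/9$.

We define random configurations with stars, the \emph{shapes} $Y_t$. Let $Y_0$ be $\cdots00\,{*}\,11\cdots$ with the star at 0. To define $Y_{t+1}$, shift $p$ independent copies of $Y_t$ by independent uniform $U_0,\dots,U_{p-1}\in\{0,\dots,V_{t+1}-1\}$, interleave them, make a starred $V_{t+1}$-sort, and shift by $-\sum_jU_j$. Let $X_t$ be the configuration underlying $Y_t$.

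\begin{lemma}\label{Lcan}
$Y_{t+1}$ is independent of $\sum_jU_j\bmod V_{t+1}$. Moreover, suppose that the $U_j$ are replaced by independent translates $Z_j$ of $-\Bi(m)$, where $L^4V_{t+1}^2\le m\le n^2$. Then the result before the last shift is close in distribution to $\tau_ZY_{t+1}$, with $Z:=\sum_jZ_j$ independent of $Y_{t+1}$.
\end{lemma}

\begin{proof}
Write $V:=V_{t+1}$. Since $\gcd(p,V)=1$, increasing one $U_j$ by $V$ amounts to replacing a 1 by a 0 in every class mod $V$, keeping the numbers of stars. This shifts the sorted result by $V$. Thus the conditional distribution of $Y_{t+1}$ depends only on the residues $U_j\bmod V$.

Shifting the interleaving by 1 shows that this distribution is unchanged when $(U_j)$ is replaced by $(U_{p-1}+1,U_0,\dots,U_{p-2})$. Its average over all residues with a given sum is therefore independent of the sum. This proves the first claim.

For the second, it now suffices to show that $(Z_j\bmod V)_{j<p-1}$ is, up to a negligible error, uniform and independent of $Z$. Consider a joint Fourier coefficient $\prod_j\E e((\alpha+h_j/V)Z_j)$, with $h_{p-1}=0$ and some $h_j\not\equiv0\pmod V$. For some $j$ we have $\|\alpha+h_j/V\|\ge1/(2V)$, so the coefficient is at most $e^{-L^4}$ in modulus by \eqref{cos}. There are only $n^{O(1)}$ possible values, and Fourier inversion completes the proof.
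\end{proof}

By the first claim, a fixed class mod $V_{t+1}$ before the last shift is a uniformly random class of $Y_{t+1}$. It is made up of independent uniformly random classes mod $V_{t+1}$ of the $p$ copies of $Y_t$. All recursions below use this observation.

\begin{lemma}\label{Lshape}
W.v.h.p., $|w_{V_t}(c;X_t)-w_1(X_t)|\le L^3p^{t/2}$ for all $c$. Furthermore, the expected number of stars in $Y_t$ is at least $V_t/6$.
\end{lemma}

\begin{proof}
Let $\Delta_t:=w_{V_t}(c;X_t)-w_1(X_t)$ for a uniformly random $c$. By \eqref{add}, $\Delta_{t+1}$ is distributed as the sum of $p$ independent copies of $\Delta_t+\varepsilon$, where $\varepsilon:=w_{V_{t+1}}(c;X_t)-w_{V_t}(c;X_t)$. Here $|\varepsilon|\le V_{t+1}/2$, and $\E(\varepsilon\mid\Delta_t)=0$ by \eqref{avg}. Induction gives $\E e^{z\Delta_t}\le\exp(3tp^tz^2/2)$, which implies the first claim.

The probability $\pi_t$ that a random class mod $V_t$ has a star satisfies $\pi_0=1$ and $\pi_{t+1}=1-(1-\pi_tV_t/V_{t+1})^p$. If $p=2$, a splitting time is followed by at least two other times. Since both $1-(3/4)^3$ and $1-(5/6)^8$ exceed $1/2$, we have $\pi_t\ge1/2$ at splitting times, and $\pi_t\ge1/6$ always.
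\end{proof}

\subsection{Correlations}
With $V=V_t$, and $\theta_V$ evaluated for $X_t$, define for $D,h\in\Z/V\Z$
\begin{align*}
\psi_t(\alpha,D)&:=\E\frac1V\sum_{c\bmod V}e\bigl(\alpha(\theta_V(c+D)-\theta_V(c))/V\bigr),\\
\mu_t(\alpha,h)&:=\E\Bigl|\frac1V\sum_{c\bmod V}e\bigl((h+\alpha)\theta_V(c)/V\bigr)\Bigr|^2
=\frac1V\sum_De(hD/V)\psi_t(\alpha,D).
\end{align*}
Then $\mu_t(\alpha,\cdot)$ is a probability distribution. Let $\psi'_t$ and $\mu'_t$ be the same quantities for $X_t$ with $V=V_{t+1}$. By \eqref{add},
\begin{equation}\label{merge}
\psi_{t+1}(\alpha,pD)=\psi'_t(\alpha,D)^p.
\end{equation}
Hence $\mu_{t+1}(\alpha,\cdot)$ is the $p$-fold convolution of $\mu_t'(\alpha,\cdot)$, up to an automorphism of the group.

At a splitting time, the first ones mod $vV_t$ are at $\theta_{V_t}(c)+lV_t$, $0\le l<v$. Thus, with $F(y):=|v^{-1}\sum_{l=0}^{v-1}e(ly)|^2$ and $y_i:=(\alpha+i)/v$,
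\begin{equation}\label{split}
\mu_t'(\alpha,vh+i)=F(y_i)\,\mu_t(y_i,h).
\end{equation}
For $|\alpha|\le\frac12$, let $i$ run through a complete residue system mod $v$, containing 0, such that all $|y_i|\le\frac12$. Then $\sum_iF(y_i)=1$, and Fourier inversion of \eqref{split} yields
\begin{equation}\label{split2}
|\psi_t'(\alpha,D)|\le\sum_iF(y_i)\,|\psi_t(y_i,D)|.
\end{equation}

\begin{lemma}\label{Lcorr}
There is a constant $\gamma>v^2\log v$ such that if $D$ has order $v^j>1$ in $\Z/V_t\Z$ and $|\alpha|\le\frac12$, then
\[
|\psi_t(\alpha,D)|\le\exp\bigl(-\lambda_t\alpha^2(\gamma j-O(1))\bigr).
\]
The constants do not depend on $t_*$.
\end{lemma}

\begin{proof}
Follow $D$ backwards through \eqref{merge} and \eqref{split2}. It became nonzero at the $j$th last splitting time. We propagate bounds of the form
\begin{equation}\label{H}
|\psi|\le e^{-\lambda H(\alpha)},\qquad H(\alpha):=\alpha^2(s-\beta|\alpha|),\qquad1\le\beta\le s,
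\end{equation}
where $\lambda$ is divided by $v^2$ in a split and multiplied by $p$ in \eqref{merge}. Clearly \eqref{merge} preserves \eqref{H}.

In the split at which $D$ becomes nonzero, $D=lV_t$ with $0<l<v$. The difference in the definition of $\psi'_t$ is then $lV_t$ or $(l-v)V_t$, with probabilities $1-l/v$ and $l/v$. Thus $|\psi_t'|^2\le1-\frac89\sin^2\pi\alpha\le e^{-2\alpha^2}$. Since $\lambda_t/v^2<1$, \eqref{H} holds with $s=\beta=1$.

Consider a later split. We have $H'(y)\ge sy/2$ on $[0,\frac12]$, and $|y_i|\ge(1-|\alpha|)/v$ for $i\ne0$. Since $\lambda_t\ge1$, \eqref{split2} gives $|\psi'_t|\le\exp(-\lambda_tH(y_0)-g)$, where
\[
g:=\bigl(1-F(y_0)\bigr)\bigl(1-e^{-s(1-2|\alpha|)/(4v^2)}\bigr)\ge0.
\]
Consequently, \eqref{H} holds after the split with $s$ replaced by $s+\gamma$, provided that $g\ge\lambda_ty_0^2\bigl(\gamma-\beta|\alpha|(1-1/v)\bigr)$ for all $|\alpha|\le\frac12$. It suffices that
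\begin{equation}\label{gain}
g\ge p\gamma y_0^2\qquad\text{when }|\alpha|<2\gamma/\beta.
\end{equation}

Now $1-F(y)\sim\frac{\pi^2}3(v^2-1)y^2$ as $y\to0$. Hence \eqref{gain} holds for $\beta=1$ and a small $\gamma>0$, so $s$ exceeds any given constant after $O(1)$ splits. We may then increase $\beta$, which only weakens \eqref{H}. For any $\gamma<\pi^2(v^2-1)/(3p)$, \eqref{gain} holds if $\beta$ is a sufficiently large constant and $s\ge\beta$. Finally,
\[
\frac{\pi^2(v^2-1)}{3pv^2}=
\begin{cases}\pi^2/12>\log2,&(p,v)=(3,2),\\4\pi^2/27>\log3,&(p,v)=(2,3),\end{cases}
\]
so we can take $\gamma>v^2\log v$.
\end{proof}

Fix a small $\eta>0$ with $\gamma(1-\eta)^2>v^2\log v$, and then $t_*$ so large that $\lambda_a\eta^2\gamma>\log v$. At most $v^j$ elements have order $v^j$. Hence Lemma~\ref{Lcorr} gives $\sum_D|\psi_t(\alpha,D)|=O(1)$, and so
\begin{equation}\label{sup}
\mu_t(\alpha,h)=O(1/V_t),
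\end{equation}
in two cases: when $t$ is a splitting time and $(1-\eta)/v\le|\alpha|\le\frac12$, and when $t=a$ and $\eta\le|\alpha|\le\frac12$.

\begin{lemma}\label{Lvar}
If $\gcd(q,v)=1$ and $c$ is uniformly random mod $q$, then
\[
\E\bigl(w_q(c;X_a)-w_1(X_a)\bigr)^2=O(LqV_a+q^2).
\]
\end{lemma}

\begin{proof}
Let $R_t\ge0$ be the least number such that $\mu_t(\alpha,h)\le R_t\alpha^2/\ord(h)$ for all $h\ne0$ and $|\alpha|\le\eta$; thus $R_0=0$. In \eqref{split}, the case $i=0$ preserves the order of $h$ and divides $\alpha$ by $v$. For $i\ne0$, we have $F(y_i)=O(\alpha^2)$, and \eqref{sup} applies. Hence a split replaces $R_t$ by at most $\max(R_t/v^2,O(1))$.

A $p$-fold convolution multiplies the bound by at most $p$, since in a cyclic $v$-group some term of a sum has at least the order of the sum. It follows that $R_t=O(\lambda_t)=O(1)$. Together with \eqref{sup} for $t=a$, this shows that
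\begin{equation}\label{spec}
\mu_a(\alpha,h)=O\bigl(\alpha^2/\ord(h)\bigr),\qquad h\ne0,\quad|\alpha|\le\tfrac12.
\end{equation}

Write $V:=V_a$, and consider the rational function
\[
\Gamma(z):=\sum_iX_a(i)z^i=\frac1{1-z^V}\sum_{c\bmod V}z^{\theta_V(c)}.
\]
Its value at a $q$th root of unity $\zeta\ne1$ does not change if $X_a$ is replaced by $S_qX_a$. By l'H\^opital's rule, $\Gamma(\zeta)=-q^{-1}\sum_c\theta_q(c)\zeta^c$. By Parseval's identity and \eqref{avg}, the expectation in the lemma equals $\sum_{l=1}^{q-1}\E|\Gamma(e(l/q))|^2$.

Write $lV/q=h+\alpha$ with $h\in\Z$ and $0<|\alpha|\le\frac12$. The $l$th term is then at most $V^2\mu_a(\alpha,h)/(16\alpha^2)$. The terms with $h\equiv0\pmod V$ contribute at most $\sum_l\|l/q\|^{-2}=O(q^2)$. If $h$ has order $m>1$, then $0<\|ml/q\|\le m/(2V)$, which holds for at most $mq/V$ values of $l$. By \eqref{spec}, these contribute $O(qV)$. There are $O(L)$ possible orders.
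\end{proof}

\section{Sorting all but the extreme keys}\label{Spf2}

Let $\kappa:=\lceil L^{13}\rceil$. Let one of $A,B$ be a power of 2 and the other a power of 3, and let $M\ge1$. We say that a random $AB$-sorted configuration has \emph{type $(A,B,M)$} if the following hold.
\begin{itemize}
\item[(a)] There is a $\sigma$-field $\cG$ such that w.v.h.p., conditioned on $\cG$, the variables $\theta_{AB}(c)/(AB)$ are independent translates of $-\Bi(\kappa+1)$.
\item[(b)] W.v.h.p., $|w_q(c)-w_1|\le M\sqrt{ABq}$ for all $c$, whenever $q\mid B$ or $B\mid q\mid AB$.
\end{itemize}

Suppose that $A=p^a$ and that $B$ is a power of $v$. Let $C$ be the least power of $p$ with $C\ge L^4\sqrt A$, and $b$ the least power of $v$ with $b\ge L^{20}$. Let $q_t:=AB/p^t$. A \emph{round} consists of the operators $S_{q_tV_t}$, $t=1,\dots,a$, followed by $S_{BC/b}$.

\begin{lemma}\label{Lround}
Suppose that $AB\le n$, that $a$ is large, and that $b,C\le B$. A round turns a configuration of type $(A,B,M)$ into one of type $(B/b,C,L^{15}M)$. Moreover, w.v.h.p.\ the width after the first $t$ operators is $O(L^3Mq_tV_t)$, for $0\le t\le a$.
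\end{lemma}

\begin{proof}
Condition on $\cG$. In each class mod $AB$, regard one of the $\kappa+1$ bits in (a) as hidden by a star, and carry out the first $a$ operators as starred sorts. A \emph{bundle} at time $t$ is a class mod $q_t$, rescaled to a configuration on $\Z$. The bundles at time $t$ are independent. Each bundle at time $t+1$ is obtained by interleaving $p$ of them and making a starred $V_{t+1}$-sort.

By Lemma~\ref{Lcan} and induction, each bundle at time $t$ is close in distribution to $\tau_ZY_t$, where $Z$ is a translate of $-\Bi(\kappa p^t)$, independent of $Y_t$. (The errors from the $O(n)$ interleavings add.) Since $w_{q_t}$ has not changed up to time $t$, (b) and Lemma~\ref{Lshape} give, w.v.h.p.,
\[
|w_{q_tV_t}(c)-w_1|\le(L^3+M)q_tp^{t/2}\qquad\text{for all }c.
\]
The configuration is $q_tV_t$-sorted and $p^{t/2}=O(V_t)$, so this proves the bound on the width.

Consider the $B$ bundles at time $a$. By Lemma~\ref{Lsmooth}(1), we may assume that their shifts $Z$ are uniform mod $C$. We may also condition their shapes on the bound in Lemma~\ref{Lshape}. Each bundle then has all its stars and inversions within distance $O(L^3\sqrt A)=o(C)$ of its $w_1$. For $q\mid C$ and any fixed class, the values of $w_q-w_1$ for the bundles are therefore independent and bounded by $C$. They have mean 0 by \eqref{avg}, and variance $O(qC)$ by Lemma~\ref{Lvar}.

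By \eqref{add}, Bernstein's inequality and $C\le B$, the whole configuration satisfies w.v.h.p.
\[
|w_q(c)-w_1|\le L^3\sqrt{BCq},\qquad q\mid C.
\]
Next, let $q'\mid B/b$ and $q=q'C$. Apply \eqref{add} within a class mod $q'$, which consists of $B/q'$ bundles. Hoeffding's inequality gives, w.v.h.p.,
\[
|w_q(c)-w_{q'}(c)|\le L^2q'C\sqrt{B/q'}=L^2\sqrt{BCq}.
\]
Furthermore, $w_{q'}$ has not changed, so $|w_{q'}(c)-w_1|\le M\sqrt{ABq'}\le M\sqrt{BCq}$. The last operator $S_{BC/b}$ changes none of these $w_q$. This proves (b) for the new type.

The stars of a bundle lie in distinct classes mod $C$. By Lemma~\ref{Lshape}, a given class mod $C$ of a bundle has a star with probability $\Omega(V_a/C)=\Omega(L^{-4})$. A class mod $BC/b$ consists of $b$ such classes, from different bundles, so w.v.h.p.\ it has more than $\kappa$ stars. Reveal all but $\kappa+1$ stars in each class mod $BC/b$, and let the new $\sigma$-field consist of everything visible. This proves (a).
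\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
It suffices to sort the threshold arrays with $k_0\le k\le n-k_0$, so we may assume $L^{-2}\le u\le\frac12$. Choose a power $A_0$ of 3 and a power $B_0$ of 2 with $A_0B_0=\Theta(n/L^{20})$ and $\log A_0=\sqrt2\log B_0+O(1)$. Begin with $S_{A_0B_0}$, which takes $O(\log^2L)$ passes by Lemma~\ref{Lsim}(1).

W.v.h.p., every class mod $A_0B_0$ of the input has more than $\kappa$ stars. Also,
\[
w_q(c)-w_1=-q\bigl(N(x;q,c)-|x|/q\bigr)+O(q),
\]
which is w.v.h.p.\ $O(L^2\sqrt{nq})$ for $q\mid A_0B_0$, by Hoeffding's inequality. The result thus has type $(A_0,B_0,L^{15})$.

Now make rounds, obtaining the types $(A_i,B_i,L^{15(i+1)})$, until $\log(A_iB_i)\le\sqrt L$. We have $\log A_{i+1}=\log B_i+O(\log L)$ and $\log B_{i+1}=\frac12\log A_i+O(\log L)$. Hence
\[
\log A_i=2^{-i/2}\log A_0+O(\log L),\qquad
\log B_i=2^{-i/2}\log B_0+O(\log L).
\]
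Thus there are $O(\log L)$ rounds, and the hypotheses of Lemma~\ref{Lround} hold in each.

Before the operator $S_{q_tV_t}$, the array is $pq_tV_t$-sorted, since $q_{t-1}V_{t-1}$ divides $pq_tV_t$. By Lemmas~\ref{Lround} and~\ref{Lsim}(2), in round $i$ this operator is w.v.h.p.\ carried out by $O((i+1)\log L)$ passes. The last operator of the round takes $O((i+1)^2\log^2L)$ passes by Lemma~\ref{Lsim}(1). After the final round, the width is w.v.h.p.\ $\exp(O(\sqrt L))$ by (b), so $O(L)$ further passes sort the array.

All increments have only the prime factors 2 and 3, and they do not depend on $k$. Their number is
\[
\sum_{i\ge0}O\bigl(2^{-i/2}(i+1)L\log L\bigr)+O(\log^5L)+O(L)=O(L\log L).\qedhere
\]
\end{proof}

\end{document}
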